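# Excluding minors locally: near-optimal certification and distributed recognition of every minor-closed class

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\mathcal C$ be a minor-closed class of graphs. A central question in local certification asks whether membership in $\mathcal C$ can be proved to the vertices of an $n$-vertex network by short certificates, when each vertex reads only its own certificate and those of its neighbours. Certificates of $O(\log n)$ bits are known for planar graphs, for graphs of bounded genus, and for classes of bounded treewidth. To our knowledge, no polylogarithmic bound was known in general.

We prove that $O(\log n\cdot\log\log n)$ bits suffice for *every* minor-closed class. This is optimal up to the factor $\log\log n$. We also prove that every minor-closed class can be recognized deterministically in $D\cdot\log^{O(1)}n$ rounds of the CONGEST model, where $D$ is the diameter. As an application, the answer to $k$-Disjoint Paths has certificates of $O(\log n\cdot\log\log n)$ bits in arbitrary graphs, for every fixed $k$.

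Our starting point is the theorem of Baste, Sau, and Thilikos that minor-free boundaried graphs have representatives of linear size. We show that such representatives can be routed along disjoint paths of the graph they replace, and we combine this with separators and a recursive renaming scheme.

## 1 Introduction

Fix a finite family $\mathcal F$ of graphs, and write $\mathsf{exc}(\mathcal F)$ for the class of graphs that have no minor in $\mathcal F$. By the Graph Minor Theorem [27], every minor-closed class has this form. Examples are the graphs that embed in a given surface, the linklessly and the knotlessly embeddable graphs, and the yes-instances of $\mathcal F$-M-Deletion for a fixed solution size. A sequential algorithm can test membership in $\mathsf{exc}(\mathcal F)$ in cubic time [26], and even in almost-linear time [25].

We consider the same problem when the graph is a communication network and nobody sees all of it. In *local certification* [22, 24], an untrusted prover gives each vertex a certificate, and each vertex accepts or rejects after reading the certificates in its closed neighbourhood. The cost is the length of the longest certificate. In the CONGEST *model* there is no prover, and the vertices must find the answer by exchanging short messages. The cost is the number of rounds.

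The presence of a fixed minor is easy to certify, since the prover can exhibit a model. The difficulty is to certify its *absence*.

**Previous work.** Feuilloley, Fraigniaud, Montealegre, Rapaport, Rémila, and Todinca [13] certified planarity with $O(\log n)$ bits. They also showed that $\Omega(\log n)$ bits are needed for $\mathsf{exc}(\{K_t\})$, for every $t\ge3$. The upper bound was extended to every fixed surface in [14] and by Esperet and Lévêque [11]. These works raised the question of whether all minor-closed classes have short certificates.

Bousquet, Feuilloley, and Pierron [6] obtained $O(\log n)$ bits for several small excluded minors. When $\mathcal F$ contains a planar graph, the class has bounded treewidth, and a meta-theorem of Fraigniaud, Montealegre, Rapaport, and Todinca [16] gives $O(\log^2n)$ bits. This was improved to $O(\log n)$ by Baterisna and Chang [4] for bounded pathwidth, and by Cook, Kim, and Masařík [8] for bounded treewidth. For arbitrary minor-closed classes, Esperet and Norin [12] gave *approximate* schemes, which need only reject graphs that are far from the class.

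In the CONGEST model, Ghaffari and Haeupler [18] compute planar embeddings in $O(D\log n)$ rounds. Chang and Su [7] solve the approximate recognition problem for minor-closed classes that are closed under disjoint union.

The exact results above rely on an embedding or on a decomposition of bounded width. The same limitation once applied to algorithms for hitting minors on graphs of bounded treewidth. Baste, Sau, and Thilikos [3] removed it by proving that a minor-free graph with $t$ boundary vertices is equivalent, with respect to small minors, to a graph with $O(t)$ vertices.

**Our results.** We show that a strengthening of the theorem of [3] removes the limitation in both distributed settings.

**Theorem 1.** *Every minor-closed class has a local certification with certificates of $O(\log n\cdot\log\log n)$ bits.*

**Theorem 2.** *For every minor-closed class $\mathcal C$, there is a deterministic CONGEST algorithm that decides whether an arbitrary connected network belongs to $\mathcal C$ in $D\cdot\log^{O(1)}n$ rounds.*

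Theorem 1 falls short of the lower bound $\Omega(\log n)$ by a factor $\log\log n$, and we do not close this gap. In Theorem 2, $\Omega(D)$ rounds are needed already to tell a path from a cycle. The hidden constants depend on the class, and we do not estimate them.

We also obtain a result about graphs that exclude no minor. In $k$-Disjoint Paths, we are given distinct terminals $s_1,t_1,\dots,s_k,t_k$, and we ask for vertex-disjoint paths joining each $s_i$ to $t_i$.

**Corollary 3.** *For every fixed $k$, both the yes-instances and the no-instances of $k$-Disjoint Paths on arbitrary connected graphs have a local certification with $O(\log n\cdot\log\log n)$ bits. On networks that exclude a fixed minor, the problem can be decided in $D\cdot\log^{O(1)}n$ rounds.*

**Organization of the paper.** Section 2 outlines the proofs, and Section 3 contains the preliminaries. Section 4 proves the combinatorial result on which everything rests. Sections 5, 6, and 7 prove Theorem 1, Theorem 2, and Corollary 3, respectively. Section 8 lists open questions.

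## 2 Overview of the proofs

We shrink the graph to constant size by replacing subgraphs with smaller equivalent ones. This is the principle of graph reduction for bounded treewidth [2, 5]. Combining small replacements with separators is the idea behind separator-based sparsification [10]. Our task is to make such a process checkable, and computable, inside the original network.

▶ A minor-free graph with $m$ edges can be divided into parts of at most $s$ edges whose boundaries have total size $O(m/\sqrt s)$. Replacing every part by a representative of linear size therefore shrinks the graph by a factor $\Omega(\sqrt s)$.

▶ The representatives of [3] are abstract graphs, and the network must be able to communicate along their edges. Even constant congestion per replacement would be too much, because it multiplies over $\Theta(\log n)$ successive replacements. We therefore colour some edges *red*, meaning that they are to be contracted. We prove that every connected minor-free part contains a *subdivision* of an equivalent coloured graph of linear size (Theorem 13). Every graph in the process is then a topological minor of the network, so the congestion is always one.

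▶ To certify one replacement, the vertices of a part must check that they form the graph claimed by the prover, and not some larger graph that looks the same locally. This requires distinct names. Using the original identifiers in every step would cost $\Theta(\log^2n)$ bits.

▶ Instead, each part gives its vertices new, shorter names before it is processed. To shrink a graph by a factor of about $\lambda^2$, we shrink it twice by a factor of about $\lambda$, each time inside parts of size $O(\lambda^2)$. This gives a recurrence of the form $b(\lambda^2)=2b(\lambda)+O(\log\lambda)$ for the certificate length, and hence Theorem 1.

▶ For Theorem 2, low-congestion shortcuts [19] let us send messages along all the subdivision paths at once. It remains to find a division into parts of constant size by a local algorithm. The main point here is the treatment of vertices of large degree.

## 3 Preliminaries

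### 3.1 Basic definitions

Throughout Sections 3 to 6, we fix a minor-closed class $\mathcal C=\mathsf{exc}(\mathcal F)$. We may assume that $\mathcal F$ is finite and non-empty. We also fix $h\ge4$ such that every graph in $\mathcal F$ has at most $h$ vertices and at most $h$ edges. All graphs in $\mathcal C$ are then $K_h$-minor-free. Since $h\geq 4$, subdividing edges preserves $K_h$-minor-freeness. All constants depend only on $\mathcal F$.

For a vertex set $X$, we write $N(X)$ for the set of vertices outside $X$ with a neighbour in $X$, and $N[X]=X\cup N(X)$. Treewidth is denoted by $\mathsf{tw}$.

### 3.2 Formal definition of the problems

A *network* is a connected simple graph with $n$ vertices, which have distinct identifiers in $\{1,\dots,n^{O(1)}\}$.

A *local certification* of $\mathcal C$ with $f(n)$ bits is a rule by which a vertex accepts or rejects, given its identifier, its certificate, and the certificates of its neighbours. It must satisfy two conditions.

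- If $G\in\mathcal C$, then some certificates of at most $f(n)$ bits make all vertices accept.
- If $G\notin\mathcal C$, then for all certificates, of any length, some vertex rejects.

In the CONGEST model, computation proceeds in synchronous rounds. In each round, $O(\log n)$ bits may be sent along each edge in each direction. At the end, every vertex must know the answer.

### 3.3 Pieces, equivalence, and reductions

A *marked graph* is a loopless multigraph whose edges are coloured black or red. Its *value* $[P]$ is the simple graph obtained by contracting the red edges, deleting loops, and merging parallel edges. We regard a simple graph as a marked graph with black edges only. The words "connected", "degree", and "$K_h$-minor-free" refer to the underlying multigraph and ignore the colours.

A *piece* is a pair $(P,B)$, where $P$ is a marked graph and $B\subseteq V(P)$ is its *boundary*. A *context* for $B$ is a marked graph $F$ that contains $B$ and whose other vertices, and all of whose edges, are new. Two pieces with the same boundary are *equivalent*, written $(P,B)\equiv(P',B)$, if
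$$[F\cup P]\in\mathcal C\iff[F\cup P']\in\mathcal C\qquad\text{for every context }F.$$
This is stronger than the equivalence used in [3] in one respect: a context may add edges between boundary vertices, and it may identify them through red edges.

A *reduction* of a connected piece $(P,B)$ is a connected marked graph $P'$ such that

- $B\subseteq V(P')\subseteq V(P)$ and $(P',B)\equiv(P,B)$;
- every edge of $P'$ is assigned a path of $P$ with the same ends, called its *route*;
- the routes are edge-disjoint, and no internal vertex of a route lies in $V(P')$ or on another route.

The colour of an edge of $P'$ need not be related to the colours on its route. Since $P'$ is a topological minor of $P$, it has at most as many edges as $P$, and it is $K_h$-minor-free if $P$ is. A reduction of $(P',B)$ is again a reduction of $(P,B)$.

A *division* of $P$ is a partition of its edges into connected subgraphs $P_1,\dots,P_p$, called *parts*. We write $\partial P_i$ for the set of vertices of $P_i$ that also belong to another part.

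**Lemma 4.** *Let $(P,B)$ be a connected piece with a division $P_1,\dots,P_p$. For each $i$, let $B_i\subseteq V(P_i)$ contain $\partial P_i\cup(B\cap V(P_i))$, and let $P_i'$ be a reduction of $(P_i,B_i)$. Then $P'=\bigcup_iP_i'$ is a reduction of $(P,B)$.*

*Proof.* Replace the parts one at a time. A context for $B$, together with the other parts and the vertices of $B_i$, is a context for $B_i$. Hence each step preserves equivalence. Each $P_i'$ is connected and contains $\partial P_i$, so $P'$ is connected. Internal vertices of routes in $P_i$ avoid $B_i$, so they belong to no other part. ∎

### 3.4 Sparsity and divisions

The following facts are standard; see, for example, [15, 23].

**Proposition 5.** *There is an integer $d\geq1$ such that every $K_h$-minor-free simple graph $G$ has an orientation of maximum out-degree at most $d$. Moreover, for every non-empty $Y\subseteq V(G)$, the components of $G-Y$ have at most $d|Y|$ distinct neighbourhoods.*

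We also need a version of Frederickson's divisions [17].

**Lemma 6.** *There is an integer $\delta\geq 1$ such that, for every $s\ge1$, every $K_h$-minor-free multigraph with $m$ edges has a division into parts of at most $s$ edges with $\sum_i|\partial P_i|\le\delta m/\sqrt s$.*

*Proof.* Consider a set of $m'\ge2$ edges. Subdivide each of them once, give weight one to the new vertices and weight zero to the others, and apply the weighted separator theorem of Alon, Seymour, and Thomas [1]. Distribute the edges whose new vertex is in the separator so as to balance the two sides. This splits the set into two sets of at most $2m'/3$ edges each, which share $O(\sqrt{m'})$ vertices.

Split recursively until all sets have at most $s$ edges. When a set of size $m'$ is split, charge $O(1/\sqrt{m'})$ to each of its edges. The charges to one edge grow geometrically and sum to $O(1/\sqrt s)$. A vertex that lies in $q\ge2$ final sets was shared in $q-1\ge q/2$ splits, which gives the bound. Finally, replace each set by its connected components. This does not change the sum. ∎

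## 4 Reductions of linear size

### 4.1 Irrelevant vertices

We use the *$(a,r,\ell)$-apex-wall triples* of [3, Section 4]. Such a triple $(A,W,\mathfrak R)$ in a simple graph $G$ consists of a set $A$ of at most $a$ vertices, a wall $W$ of height $r$ in $G-A$, and a witness $\mathfrak R$ that $W$ is flat. It is required to be regular and homogeneous. We need only the following features of the definition.

- The witness specifies a separation $(X,Y)$ of $G-A$ with $V(W)\subseteq Y$. It also specifies a decomposition of $G[Y]$ into *flaps*, where each flap $L$ has a set $\partial L$ of at most three base vertices. Given this separation, flatness and regularity are conditions on $G[Y]$, $X\cap Y$, and $W$ only.
- The *folio* of a flap $L$ is the set of boundaried graphs with at most $\ell$ edges and at most $\ell$ non-boundary vertices that are topological minors of $G[A\cup V(L)]$ with boundary $A\cup\partial L$. Boundary vertices are always branch vertices.
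- *Homogeneity* means that the set of folios of the flaps associated with a brick is the same for all internal bricks of $W$.
- A set $B$ *affects* the triple if $B\setminus A$ meets $N[Y]$.

**Proposition 7** (Baste, Sau, and Thilikos [3]). *There are integers $a,r,\ell,w$, depending only on $h$, such that the following hold for every simple graph $G$ and every $B\subseteq V(G)$.*

1. *Let $v$ be a central vertex of the wall of an $(a,r,\ell)$-apex-wall triple that is not affected by $B$. Let $K$ be a simple graph with $V(K)\cap V(G)=B$ and $K[B]=G[B]$. Then $K\cup G$ and $(K\cup G)-v$ have the same minors with at most $h$ vertices and at most $h$ edges.*
2. *If $G$ is $K_h$-minor-free and $B$ affects every $(a,r,\ell)$-apex-wall triple, then $\mathsf{tw}(G-Z)\le w$ for some set $Z$ with $|Z|\le|B|$.*

The first statement is the main theorem of Section 5.4 of [3], as it is applied at the end of that section. The second follows from the claim proved in Appendix B.1 of [3]. We first extend the first statement to our contexts.

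**Lemma 8.** *In the situation of Proposition 7(1), we have $v\notin B$ and $(G,B)\equiv(G-v,B)$.*

*Proof.* Since $v\in Y$, we have $v\notin B$. Let $F$ be a context. Let $G'$ and $K$ be the subgraphs of $[F\cup G]$ induced by the images of $V(G)$ and $V(F)$, respectively. Let $B'$ and $A'$ be the images of $B$ and $A$. Then $[F\cup G]=K\cup G'$ and $K[B']=G'[B']$. The graph $G'$ arises from $G$ by identifying vertices of $B$ and adding edges inside $B'$. We show that the triple survives in $G'$, with apex set $A'$.

The set $B\setminus A$ avoids $N[Y]$. Hence $G[Y]$ and $X\cap Y$ are unchanged, we still have a separation of $G'-A'$, and $B'\setminus A'$ avoids the closed neighbourhood of $Y$. So the wall remains flat and regular, and it is not affected by $B'$.

For every flap $L$, the graph $G'[A'\cup V(L)]$ arises from $G[A\cup V(L)]$ by identifying vertices of $A$ and adding edges between them. These operations are the same for all flaps. For each operation, the new folio is determined by the old one:

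- After an edge $e$ is added between two apices, a boundaried graph $Q$ within the size bounds is in the new folio exactly when $Q-e$ is in the old folio.
- After two apices are identified, $Q$ is in the new folio exactly when it arises from a member of the old folio by this identification, with no loop or parallel edges being created. Indeed, each edge of a model at the merged vertex comes from an edge at one of the two apices.

Thus flaps with equal folios keep equal folios, and homogeneity is preserved. By Proposition 7(1), $K\cup G'$ belongs to $\mathcal C$ if and only if $(K\cup G')-v=[F\cup(G-v)]$ does. ∎

### 4.2 Bounding the size of minimal minors

Let $(G,B)$ be a piece with $G$ simple. A *rooted minor* of it is obtained by deleting edges, deleting vertices outside $B$, and contracting edges with at most one end in $B$. If $R$ is a rooted minor of $G$, then $[F\cup R]$ is a minor of $[F\cup G]$ for every context $F$. This gives the following.

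**Observation 9.** *If $R$ is a rooted minor of $R'$, $R'$ is a rooted minor of $G$, and $(R,B)\equiv(G,B)$, then $(R',B)\equiv(G,B)$.*

Call a simple piece *minimal* if it has no equivalent proper rooted minor. The next argument is standard for protrusions; compare [15].

**Lemma 10.** *For every $b$, there are only finitely many minimal pieces with at most $b$ boundary vertices, up to isomorphism.*

*Proof.* Fix the boundary. The property $[P]\in\mathcal C$ of marked graphs is expressible in monadic second-order logic, so $\equiv$ has finitely many classes [9]. The minimal pieces in one class form an antichain under rooted minors. This antichain is finite, because graphs with a fixed set of labelled roots are well-quasi-ordered under rooted minors [27, 28]. ∎

**Proposition 11** (Kim et al. [23]; see also [15]). *For all $h$ and $w$, there is an integer $\alpha$ with the following property. If $G$ is $K_h$-minor-free and $\mathsf{tw}(G-Z)\le w$, then there is a set $Z'\supseteq Z$ with $|Z'|\le\alpha|Z|$ such that every component of $G-Z'$ has at most $\alpha$ neighbours.*

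**Lemma 12.** *Every minimal $K_h$-minor-free piece $(R,B)$ with $B\ne\emptyset$ has $O(|B|)$ vertices.*

*Proof.* By minimality and Lemma 8, the set $B$ affects every $(a,r,\ell)$-apex-wall triple of $R$. Take $Z$ from Proposition 7(2), and apply Proposition 11 to $Z\cup B$. We obtain a set $Z'\supseteq B$ with $|Z'|\le2\alpha|B|$.

Group the components of $R-Z'$ by their neighbourhoods. By Proposition 5, there are at most $d|Z'|$ groups. For the group with neighbourhood $N$, let $R_N$ consist of its components, the set $N$, and the edges between these components and $N$.

The piece $(R_N,N)$ is minimal. Otherwise, substituting an equivalent proper rooted minor for it would give an equivalent proper rooted minor of $(R,B)$. As $|N|\le\alpha$, Lemma 10 bounds the size of $R_N$ by a constant. Hence $|V(R)|=O(|Z'|)=O(|B|)$. ∎

### 4.3 From minors to reductions

**Theorem 13.** *There is an integer $c\geq1$ such that every connected $K_h$-minor-free piece $(P,B)$ with $B\neq\emptyset$ has a reduction with at most $c|B|$ edges.*

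*Proof.* Let $G=[P]$, and let $\bar B$ be the image of $B$ in $G$. Let $(R,\bar B)$ be a minimal rooted minor equivalent to $(G,\bar B)$. By Lemma 12, it has $O(|B|)$ vertices.

Take the branch sets of a model of $R$ in $G$. Since $G$ is connected, they extend to a partition of $V(G)$ into connected sets. Distinct vertices of $\bar B$ lie in distinct sets. Let $R'$ be the simple graph obtained by contracting every set. It contains $R$ as a spanning subgraph, so $(R',\bar B)\equiv(G,\bar B)$ by Observation 9. Moreover, $R'$ is connected, and it has $O(|B|)$ edges by Proposition 5.

Pull the partition back to a partition of $V(P)$ into connected classes. For each edge of $R'$, choose one edge of $P$ between the two corresponding classes, and colour it black. Call a vertex *special* if it lies in $B$ or is an end of a chosen edge. Every class contains a special vertex. In each class, choose an inclusion-minimal tree that contains its special vertices, and colour this tree red. Finally, suppress the non-special vertices of degree two in these trees. Let $P'$ be the resulting marked graph, with the evident routes.

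The graph $P'$ is connected. All leaves of the trees are special, so the number of red edges is at most twice the number of special vertices. Hence $|E(P')|\le2|B|+5|E(R')|=O(|B|)$.

It remains to check equivalence. Two vertices of $B$ are identified in $[P']=R'$ exactly when they are identified in $[P]=G$. Given a context $F$ for $B$, let $\bar F$ be obtained by making these identifications in $F$ and deleting loops. Then $[F\cup P]=[\bar F\cup G]$ and $[F\cup P']=[\bar F\cup R']$. Thus $(P',B)\equiv(P,B)$. ∎

For pieces of bounded size, both the equivalence relation and the reductions of Theorem 13 can be stored in a finite table. Our verifier and our algorithm contain such tables.

## 5 Certifying a reduction

### 5.1 Protocols

We first put labels on edges, and move them to the vertices at the end. A *named piece* is a connected piece whose vertices have distinct positive integers as *names*.

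A *protocol* is a rule that each vertex of a named piece applies to a labelling of the edges. The vertex knows its name, whether it is in the boundary, and the colours and labels of its incident edges. It either rejects or accepts, and if it accepts, it declares itself *kept* or *not kept*. Every label contains an *output field* with value "unused", "black", or "red". By convention, a vertex without edges accepts and is kept.

A protocol is *sound* if, on every named piece, every labelling accepted by all vertices describes a reduction $P'$ in the following sense:

- the vertices of $P'$ are the kept vertices;
- the used edges are the edges of the routes;
- along each route, the output field is the colour of the corresponding edge of $P'$.

We call $P'$ the *output*. Soundness does not assume that the piece is minor-free. We now give one basic protocol and two ways to build new protocols.

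**The basic protocol.** Let $s_0$ be a constant. In the protocol $\Pi_0$, the label of an edge $e$ contains

- a connected named piece $Q$ with at most $s_0$ edges, which are numbered;
- a reduction of $Q$, together with its routes;
- the number of the edge of $Q$ that $e$ claims to be.

A vertex checks that all its labels contain the same $Q$ and the same reduction, and that this reduction is valid. It checks that its name occurs in $Q$ with the correct boundary status. It checks that the numbers on its edges list the edges of $Q$ at this name exactly once each, with the correct colours. Finally, it checks that the output fields agree with the reduction. It is kept if its name is a vertex of the reduction.

**Lemma 14.** *The protocol $\Pi_0$ is sound.*

*Proof.* Suppose that all vertices accept. By connectivity, they see the same $Q$. The names and edge numbers define a map to $Q$ that is injective on vertices and bijective on the edges at each vertex. Since $Q$ is connected, this map is an isomorphism of pieces. ∎

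**Concatenation.** Let $\Pi$ and $\Pi'$ be protocols. In the protocol $\Pi;\Pi'$, every edge has a first label, for $\Pi$. Every edge used by the first labelling also has a second label, for $\Pi'$.

Each vertex runs $\Pi$ on the first labels. If it is not kept, it checks that its used edges have equal second labels. If it is kept, it runs $\Pi'$ on its used edges, with the second labels and with the colours given by the first output fields. A vertex is kept in the end if both protocols keep it. The output field of an edge is that of its second label, or "unused" if there is none.

**Lemma 15.** *If $\Pi$ and $\Pi'$ are sound, then so is $\Pi;\Pi'$.*

*Proof.* If all vertices accept, then the first labels describe a reduction $P'$. The second labels are constant along routes, so they form a labelling of $P'$. This labelling is accepted under $\Pi'$, so it describes a reduction of $P'$. The final output fields describe the composition of the two reductions. ∎

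**Division and renaming.** Let $\Pi$ be a protocol. The protocol $\mathsf{Div}(\Pi)$ uses the usual certificate for a spanning tree [24], together with preorder numbers. The label of an edge contains

- a *part number* and a *root name*;
- two entries, each consisting of a name and a non-empty interval of positive integers;
- an indication of whether the edge is a *tree edge* and, if so, which entry belongs to the parent;
- a label for $\Pi$, which supplies the output field.

For each part number that occurs at a vertex $v$, the vertex considers its edges with that number and checks the following.

1. They all carry the same root name $\rho$.
2. Each has exactly one entry with the name of $v$, and these entries all carry the same interval $[p,q]$.
3. If the name of $v$ is $\rho$, then none of these edges leads to a parent of $v$. Otherwise, exactly one does.
4. The intervals of the children of $v$ partition $[p+1,q]$.

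It then runs $\Pi$ on these edges under the *new name* $p$. In this run, it counts as a boundary vertex if it lies in $B$ or sees at least two part numbers. It is kept if some run keeps it.

**Lemma 16.** *If $\Pi$ is sound, then so is $\mathsf{Div}(\Pi)$.*

*Proof.* Suppose that all vertices accept. Take as parts the connected components of the subgraphs formed by the edges with a common part number. This is a division. A vertex lies in two parts exactly when it sees two part numbers.

Fix a part $P_i$. By check 1, its edges carry one root name $\rho$. The two ends of an edge have different names, so by check 2 each end reads the interval that the other has verified. By check 4, intervals grow strictly along parent edges. Following parent edges therefore ends at a vertex named $\rho$, and there is only one such vertex. Hence the tree edges form a spanning tree of $P_i$. By check 4 again, the new names are distinct.

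So $\Pi$ is run on a named piece with boundary $\partial P_i\cup(B\cap V(P_i))$, and it outputs a reduction of this piece. Lemma 4 completes the proof. ∎

### 5.2 The recursion

Let $c$ and $\delta$ be as in Theorem 13 and Lemma 6. For $j\ge0$, define
$$\lambda_j=4\cdot2^{2^j},\qquad s_j=(2c\delta\lambda_j)^2,\qquad c_0=c,\qquad c_{j+1}=c_j\Big(1+\frac2{\lambda_j}\Big).$$
Then $\lambda_{j+1}=\lambda_j^2/4$ and $\log s_j=O(2^j)$. Since $\sum_j2/\lambda_j<1/2$, we have $c_j\le2c$ for all $j$.

Let $\Pi_0$ be the basic protocol for this value of $s_0$, and set
$$\Pi_{j+1}=\mathsf{Div}(\Pi_j)\,;\,\mathsf{Div}(\Pi_j).$$
By Lemmas 14, 15, and 16, every $\Pi_j$ is sound.

**Lemma 17.** *Let $(P,B)$ be a $K_h$-minor-free named piece with $B\neq\emptyset$, with $m\le s_j$ edges, and with names at most $s_j+1$. Then $\Pi_j$ accepts a labelling with labels of $O((j+1)2^j)$ bits whose output has at most*
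$$c_j|B|+\frac m{\lambda_j}$$
*edges.*

*Proof.* We use induction on $j$, and write $b_j$ for the label length obtained. For $j=0$, label the edges with $P$ itself and the reduction from Theorem 13. Then $b_0$ is a constant.

Now suppose that the piece satisfies the assumptions for $j+1$. Apply Lemma 6 with $s=s_j$, and put $B_i=\partial P_i\cup(B\cap V(P_i))$. Each $B_i$ is non-empty, because $P$ is connected and $B\ne\emptyset$. Also,
$$\sum_i|B_i|\le|B|+\frac{\delta m}{\sqrt{s_j}}=|B|+\frac m{2c\lambda_j}.$$

Give the parts distinct numbers. In each part, choose a rooted spanning tree and number its vertices in preorder. Give each vertex the interval formed by the numbers in its subtree. The new names are at most $s_j+1$, so the induction hypothesis applies to each $(P_i,B_i)$. We obtain a labelling accepted by $\mathsf{Div}(\Pi_j)$ whose output has
$$m_1\le c_j\sum_i|B_i|+\frac m{\lambda_j}\le c_j|B|+\frac{2m}{\lambda_j}$$
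edges.

This output is again connected and $K_h$-minor-free. It has the same boundary, and it inherits the names of $P$. We treat it in the same way for the second copy of $\mathsf{Div}(\Pi_j)$, copying each label along its route. The final output has at most
$$c_j|B|+\frac{2m_1}{\lambda_j}\le c_j\Big(1+\frac2{\lambda_j}\Big)|B|+\frac{4m}{\lambda_j^2}=c_{j+1}|B|+\frac m{\lambda_{j+1}}$$
edges.

Since routes are edge-disjoint, an edge of $P$ carries at most two labels for $\Pi_j$. In addition, it carries a constant number of integers, each at most $s_{j+1}+1$. Thus $b_{j+1}\le2b_j+O(2^j)$, which gives $b_j=O((j+1)2^j)$. ∎

### 5.3 Proof of Theorem 1

Let $\Pi_0^*$ be $\Pi_0$ with the additional check that $[Q]\in\mathcal C$. In $\Pi_0^*$, a vertex without edges checks that $K_1\in\mathcal C$.

The certificate of a vertex contains its identifier, an integer $j$, a bit that says whether it lies in $B$, and a list of pairs. Each pair consists of the identifier of a neighbour and a label. A vertex checks that its identifier is stated correctly and that its neighbours have the same $j$. For each incident edge, it checks that the certificates of the two ends together provide exactly one label. Both ends then read the same label. Finally, it runs $\Pi_j;\Pi_0^*$, with identifiers as names and with all edges black.

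Suppose that all vertices accept. Then $\Pi_j$ outputs a reduction $P'$ of $(G,B)$, and $\Pi_0^*$ confirms that $[P']\in\mathcal C$. Taking the edgeless graph on $B$ as the context, we obtain $G\in\mathcal C$.

Conversely, let $G\in\mathcal C$. Let $B$ consist of one vertex. Choose the least $j$ such that $\lambda_j$ is at least $|E(G)|$ and at least the largest identifier. Then $2^j=O(\log n)$. Lemma 17 gives labels of $O(\log n\cdot\log\log n)$ bits whose output $P'$ has at most $2c+1\le s_0$ edges. We have $[P']\in\mathcal C$. So $\Pi_0^*$ accepts the labels that describe $P'$ and its trivial reduction, and these labels have $O(\log n)$ bits.

Orient $G$ as in Proposition 5, and store each label at the tail of its edge. Every vertex then stores at most $d$ labels. ∎

## 6 Computing reductions in the CONGEST model

### 6.1 Communicating along routes

We use the following consequence of the low-congestion shortcuts of Ghaffari and Haeupler [19]. For the deterministic aggregation routine, see also [20].

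**Proposition 18.** *There is a deterministic CONGEST algorithm for the following task that takes $D\cdot\log^{O(1)}n$ rounds on $K_h$-minor-free networks. We are given a set $E'$ of edges, known to their ends, and an $O(\log n)$-bit value at every vertex. Every vertex must learn the minimum value in its component of $(V,E')$.*

The algorithm of Theorem 2 first builds a breadth-first search tree in $O(D)$ rounds. Through this tree, the vertices learn $n$ and a 2-approximation of $D$. They can also count, or announce a rejection, in $O(D)$ rounds.

The algorithm maintains a reduction $J$ of $(G,\emptyset)$, initially $G$ itself. Each vertex knows whether it belongs to $J$, which of its edges lie on routes, and the colours of the corresponding edges of $J$.

**Lemma 19.** *In $D\cdot\log^{O(1)}n$ rounds, one can either simulate a CONGEST round on $J$ or correctly conclude that $G\notin\mathcal C$. In the first case, every vertex on a route learns the messages sent along it.*

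*Proof.* The interiors of the routes are vertex-disjoint paths. Each end of a route tags its message with its identifier and passes it to the next vertex. Two applications of Proposition 18, one for the minimum and one for the maximum, spread both messages over each interior.

We stop these applications after the number of rounds that suffices for $K_h$-minor-free networks. Consecutive vertices on each route then compare their results, and each end checks that its own message is present. If all checks pass, the simulation is correct. If one fails, then $G$ has a $K_h$-minor. ∎

### 6.2 Halving the number of edges

Let $d$ be as in Proposition 5, and put
$$\Delta=2c(2d^2+4d+1),\qquad s=(2\delta\Delta^2)^2.$$

**Lemma 20.** *Let $J$ be a connected $K_h$-minor-free marked graph with $m$ edges, where $s<m\le n^2$, and with identifiers of $O(\log n)$ bits. In $\log^{O(1)}n$ CONGEST rounds on $J$, one can compute a reduction of $(J,\emptyset)$ with at most $m/2$ edges.*

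*Proof.* Let $Y$ be the set of vertices of degree greater than $\Delta$, so that $|Y|\le2m/\Delta$. Let $J^\circ$ be obtained by replacing each $y\in Y$ with leaves, one for each incident edge. This graph has maximum degree at most $\Delta$. It is $K_h$-minor-free, because it is isomorphic to a subgraph of a subdivision of $J$. Each $y\in Y$ simulates its own leaves.

*Step 1: dividing $J^\circ$.* Let $E'$ be the set of edges not yet assigned to a part. Call a connected subgraph $P$ *good* if it consists of between $1$ and $s$ edges of $E'$, and at most $|E(P)|/\Delta^2$ of its vertices are incident with an edge of $E'\setminus E(P)$.

Lemma 6 gives a division of $E'$ with total boundary at most $|E'|/(2\Delta^2)$. Hence at least half of the edges of $E'$ lie in good subgraphs.

Choose a maximal family of edge-disjoint good subgraphs, and make them parts. Every good subgraph shares an edge with a chosen one. As degrees and sizes are bounded, the chosen subgraphs cover a constant fraction of $E'$. Finding the family is a maximal independent set problem on a graph of bounded degree, and one round on that graph can be simulated in constantly many rounds on $J^\circ$. So it takes $O(\log^*n)$ rounds [21].

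After $O(\log n)$ repetitions, we have a division of $J^\circ$. Let $X$ be the set of vertices that lie in more than one part. Charging each such vertex to an earliest part that contains it gives $|X|\le m/\Delta^2$.

*Step 2: forming batches.* Regard the parts as subgraphs of $J$. Since $J$ is connected and $m>s$, every part meets $X\cup Y$. For each part $P$ that avoids $X$, consider the non-empty set $V(P)\cap Y$. Group the parts that have the same set into *batches* of $\Delta$ parts, with at most one smaller batch for each set.

To do this, each such part sends its description to its vertex of $Y$ with the least identifier, and that vertex forms the batches. Each part uses only its own edges, so this takes constantly many rounds.

Merge every batch into a single part. We obtain a division $P_1,\dots,P_p$ of $J$ into parts of at most $\Delta s$ edges. Put $B_i=V(P_i)\cap(X\cup Y)$. This set is non-empty and contains $\partial P_i$.

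*Step 3: bounding the boundaries.* The vertices of $X$ contribute at most $\Delta|X|\le m/\Delta$ to $\sum_i|B_i|$.

To bound the contribution of $Y$, subdivide every edge of $J$ once and delete $X\cup Y$. Call the resulting components *fragments*. Each fragment lies within one part from Step 1. If such a part meets $X$, then each of its fragments is adjacent to $X$, since the part is connected in $J^\circ$. There are at most $\Delta|X|\le m/\Delta$ fragments of this kind. If such a part avoids $X$, it consists of a single fragment. By Proposition 5, the number of batches is at most $m/\Delta+d|Y|$.

Contract every fragment of the first kind, and one fragment from each batch. Together with $Y$, the contracted fragments form a simple bipartite $K_h$-minor-free graph with at most
$$\frac{2m}\Delta+(d+1)|Y|\le\frac{(2d+4)m}\Delta$$
vertices. Every pair $(i,y)$ with $y\in B_i\cap Y$ gives a different edge of this graph. Therefore
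$$\sum_i|B_i|\le\frac m\Delta+\frac{d(2d+4)m}\Delta=\frac m{2c}.$$

*Step 4: replacing the parts.* In each part, one vertex collects the description of $(P_i,B_i)$. It looks up a reduction with at most $c|B_i|$ edges and distributes it. This takes constantly many rounds. By Lemma 4, the union is a reduction of $(J,\emptyset)$, and it has at most $m/2$ edges. ∎

### 6.3 Proof of Theorem 2

While $J$ has more than $s$ edges, run the algorithm of Lemma 20, simulating each of its rounds by Lemma 19. Afterwards, send the new status of every edge of $J$ along its route, so that all vertices can update their information.

Reject if a simulation fails, if Step 1 exceeds its bound on the number of repetitions, if a required reduction does not exist, or if the number of edges is not halved. None of these events occurs when $G$ is $K_h$-minor-free, so each such rejection is correct. If none occurs, then $J$ remains a reduction of $(G,\emptyset)$, whatever the network is.

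After $O(\log n)$ phases, $J$ has at most $s$ edges. The root of the breadth-first search tree collects $J$, tests whether $[J]\in\mathcal C$, and announces the answer. The total number of rounds is $D\cdot\log^{O(1)}n$. ∎

## 7 Disjoint paths

We now prove Corollary 3. Each terminal knows its role as part of its input.

### 7.1 Graphs that exclude a minor

Fix $t\ge3$, and put $a_i=t+k+i$ for $1\le i\le k$. Let $G^+$ be obtained from $G$ by attaching a clique of size $a_i$ at $s_i$ and another at $t_i$, for every $i$. Each of these cliques contains its terminal and is otherwise new. Let $H$ be the graph whose $i$-th component consists of two copies of $K_{a_i}$ joined by an edge. The following kind of reduction is well known.

**Lemma 21.** *If the instance has a solution, then $H$ is a minor of $G^+$. The converse holds if $G$ is $K_t$-minor-free.*

*Proof.* For the first statement, contract each path of a solution to a single edge.

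For the converse, take a model of $H$ in $G^+$. For each of the $2k$ cliques of $H$, some block of $G^+$ meets all its branch sets and contains that clique as a minor. As $a_i\ge t$, this block is an attached clique of at least the same size. Since $2a_1>a_k$, different cliques of $H$ use different blocks.

There are exactly $2k$ attached cliques, and they have the same sizes as the cliques of $H$. So every clique of $H$ uses all the vertices of a block of its own size. The branch sets of the $i$-th component of $H$ therefore form a connected set that contains $s_i$ and $t_i$. These sets are disjoint for different $i$. ∎

Each terminal can simulate the constantly many vertices attached to it. Thus Theorem 2, applied to $\mathsf{exc}(\{H\})$ and $G^+$, gives the CONGEST statement of Corollary 3.

### 7.2 Arbitrary graphs

**Proposition 22** (Robertson and Seymour [26, Section 5]). *Let $Z\subseteq V(G)$, and suppose that $G$ has a clique model with at least $3|Z|/2$ branch sets. Suppose also that no separation $(L,R)$ of order less than $|Z|$ has $Z\subseteq L$ and a branch set contained in $R\setminus L$. Then, for every partition of $Z$ into non-empty sets $Z_1,\dots,Z_p$, there are disjoint connected subgraphs $T_1,\dots,T_p$ with $V(T_i)\cap Z=Z_i$.*

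Call a family $\mathcal X$ of vertex sets *admissible* if its members are connected, pairwise disjoint, and pairwise non-adjacent, contain no terminal, and have at most $2k$ neighbours each. Its *torso* is obtained by deleting each member $X$ and turning $N(X)$ into a clique. If $G$ is connected, so is the torso. If $G$ has a solution, so does the torso.

**Lemma 23.** *Every no-instance has an admissible family whose torso is a $K_{5k}$-minor-free no-instance.*

*Proof.* Choose an admissible family whose torso $G'$ is a no-instance with as few vertices as possible. The empty family shows that such a choice exists.

Suppose that $G'$ has a model of $K_{5k}$. Choose a separation $(L,R)$ of $G'$ of minimum order such that all terminals lie in $L$ and some branch set lies in $R\setminus L$. Its order is at most $2k$, because some branch set contains no terminal. Let $Z=L\cap R$, and let $X$ be the component of $G'-Z$ that contains this branch set. Then $X$ contains no terminal, and $N_{G'}(X)=Z$ by minimality.

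At least $3k$ branch sets avoid $Z$, and all of them lie in $X$. By the minimality of the order, Proposition 22 applies to $G'[X\cup Z]$ with these branch sets.

Let $G''$ be obtained from $G'-X$ by turning $Z$ into a clique. We claim that $G''$ is a no-instance. In a solution for $G''$, the edges inside $Z$ would form disjoint paths. Partition $Z$ into the vertex sets of these paths and singletons. Replacing the paths by the subgraphs from Proposition 22 would give a solution in $G'$.

Now merge $X$ with all members of the family that have a neighbour in $X$. The resulting set is connected in $G$, has neighbourhood $Z$, and is not adjacent to any other member. We obtain an admissible family with torso $G''$, which contradicts the choice of $G'$. ∎

*Proof of Corollary 3.* It remains to give the two certifications.

For a yes-instance, each vertex on the $i$-th path receives $i$ and its position on the path. The vertex $s_i$ checks that it has $(i,0)$, and only $s_i$ accepts this pair. The vertex $t_i$ checks that it has index $i$. A vertex with $(i,p)$, where $p>0$, checks that some neighbour has $(i,p-1)$.

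For a no-instance, take the family from Lemma 23, let $G'$ be its torso, and define $H$ with $t=5k$. By Lemma 21, $(G')^+$ is $H$-minor-free. Give its vertices the certificates from Theorem 1, and let each terminal store those of its attached clique.

Flag the vertices of every member $X$. Give each of them the list of the identifiers and certificates of the vertices of $N(X)$. For each listed vertex $u$, give each vertex of $X$ its distance to $u$ in $G[X\cup\{u\}]$. The checks are as follows.

- No terminal is flagged.
- Adjacent flagged vertices hold the same list.
- Every unflagged neighbour of a flagged vertex occurs in its list, with its true certificate.
- For each listed $u$, a flagged vertex is adjacent to the unflagged vertex $u$, or has a flagged neighbour with a smaller distance to $u$.

If these checks pass, the list held by a component of flagged vertices describes exactly its neighbourhood. Hence every unflagged vertex sees the certificates of exactly its neighbours in the torso, and the verifier of Theorem 1 can be run on $(G')^+$.

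If this verifier accepts everywhere, then $(G')^+$ is $H$-minor-free. By the first statement of Lemma 21, the torso has no solution, and so neither does $G$. Each vertex stores a bounded number of certificates of $O(\log n\cdot\log\log n)$ bits. ∎

## 8 Further research

The main remaining question is whether $O(\log n)$ bits suffice in Theorem 1. Our extra factor is the depth of the recursion in Lemma 17: each of its $O(\log\log n)$ levels spends $O(\log n)$ bits on names. The optimal schemes for surfaces certify an embedding directly. One possible route is therefore to combine the Graph Minor Structure Theorem with the methods used for bounded treewidth in [8].

Our proofs use the class only through separators, sparsity, and the existence of small reductions. Classes defined by excluded *topological* minors may contain expanders of bounded degree, so they need a different idea in place of Lemma 6. Do they also have polylogarithmic certificates?

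Finally, Theorem 2 decides whether $k$ vertices suffice to hit all models of the graphs in $\mathcal F$, for every fixed $k$. The dependence on $k$ that results from our proof is not explicit. It would be interesting to determine the best dependence on $k$ that is compatible with $D\cdot\log^{O(1)}n$ rounds.
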